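\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\opD}{D}
\DeclareMathOperator{\opE}{E}
\DeclareMathOperator{\opJ}{J}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
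\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{exam}[prop]{Example}

\begin{document}

\title{A Yau--Tian--Donaldson theorem on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a valuative stability threshold for an arbitrary Hermitian metric on a compact complex manifold, and prove that the Einstein equation for the Chern--Ricci form, twisted by a klt current of any sign, is solvable when the threshold exceeds one. This removes the K\"ahler hypothesis from the existence theorems of Berman--Boucksom--Jonsson, Zhang and Darvas--Zhang for positive classes on manifolds. In the K\"ahler case we also prove a converse that needs no positivity: uniform stability holds if and only if the Ding functional has a minimizer after every continuous quasi-psh change of the twist. Finally, we bound the threshold explicitly on all non-projective surfaces.
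\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A Fano manifold carries a K\"ahler--Einstein metric exactly when it is K-polystable~\cite{CDS,Tia15}. Berman, Boucksom and Jonsson~\cite[Theorem A]{BBJ} obtained a result of this kind for the twisted equation
\begin{equation}\label{TE}
\Ric(\om)=\om+\theta \tag{TE}
\end{equation}
on a polarized manifold, with $\theta$ a \emph{semipositive} klt current. In terms of the stability threshold $\delta_\theta$ of~\cite{FO,BlJ,BBJ}, they show that a solution exists if $\delta_\theta>1$, that existence forces $\delta_\theta\ge1$, and that existence together with uniqueness forces $\delta_\theta>1$.

Their method was extended to singular log Fano pairs in~\cite{LTW,Li}; see also~\cite{LXZ}. Zhang~\cite{Zh} removed the semipositivity of $\theta$ from the existence statement. Darvas and Zhang treated transcendental big classes, first for $\theta\ge0$~\cite{DZ24}, and recently for twists of any sign on compact K\"ahler klt pairs~\cite{DZ26}. The uniqueness problem raised in~\cite{DZ24} was solved in~\cite{LSWZ}.

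Two restrictions are common to these works. The existence proofs minimize the Ding functional, whose construction requires $\om$ to be closed. The converse statements rest on the convexity of that functional, and so require $\theta\ge0$. We address both restrictions here.

\subsection*{Main results}
Let $X$ be a compact connected complex manifold of dimension $n$, and $\om_0$ a Hermitian form on $X$. We look for solutions of~\eqref{TE} of the form $\om_u=\om_0+dd^cu$, with $u$ bounded and $\om_0$-psh, where $\Ric$ is now the Chern--Ricci form. The twist must then have the form $\theta=\Ric(\om_0)-\om_0+dd^c\psi$. We call $\theta$ a \emph{klt twist} if $\psi$ is quasi-psh and $e^{-\psi}$ is integrable.

For each prime divisor $F$ over $X$ we have the twisted log discrepancy $A_\theta(F)$. In \S\ref{sec:S} we define an expected vanishing order $S(F)$, in terms of the Monge--Amp\`ere mass that a potential must spend to acquire a given pole along $F$. We then set
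$$
\delta_\theta(X,\om_0):=\inf_F\frac{A_\theta(F)}{S(F)}.
$$
When $\om_0$ is K\"ahler, this is the usual threshold (Corollary~\ref{cor:vol}). In particular, on a polarized manifold the condition $\delta_\theta>1$ is uniform Ding-stability~\cite[Theorem 7.3]{BBJ}.

\begin{thmA}
Let $(X,\om_0)$ be any compact Hermitian manifold, and $\theta$ a klt twist. If $\delta_\theta(X,\om_0)>1$, then~\eqref{TE} has a solution $\om_u$ with $u$ continuous, and the potentials of all solutions have uniformly bounded oscillation. If $\theta$ is smooth, then $\om_u$ is a smooth Hermitian metric.
\end{thmA}

On Hermitian manifolds, the Monge--Amp\`ere equations with negative or zero Einstein constant were solved by Cherrier~\cite{Che} and Tosatti--Weinkove~\cite{TW}; see~\cite{KN15,Ngu,GL23} for weak solutions. For the positive sign, a standard fixed point argument applies below Tian's $\alpha$-invariant~\cite{Tia87}, which is at most $\delta_\theta$; see also~\cite{LP} for small constants. We know of no earlier criterion of Yau--Tian--Donaldson type for~\eqref{TE} with $\om_0$ not closed. Unlike~\cite{DZ26}, we do not consider singular spaces or big classes.

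We turn to the converse. A single solution says nothing about stability when $\theta$ has no sign, since $\om_0$ solves~\eqref{TE} for $\theta=\Ric(\om_0)-\om_0$. Even solvability for all twists with given singularities does not imply stability (Example~\ref{ex:torus}). It does, however, if one asks for solutions of least energy.

\begin{thmB}
Let $(X,\om_0)$ be a compact K\"ahler manifold, and $\theta$ a klt twist. The following are equivalent:
\begin{itemize}
\item[(i)] $\delta_\theta(X,\om_0)>1$;
\item[(ii)] for every continuous quasi-psh function $f$, the class $[\om_0]$ contains a $(\theta+dd^cf)$-twisted K\"ahler--Einstein current that minimizes the corresponding Ding functional;
\item[(iii)] the Ding functional of $\theta$ is proper, that is, it tends to $+\infty$ with the Aubin energy $\opJ$.
\end{itemize}
In (ii) it is enough to consider $f$ with $dd^cf\ge-\eta\om_0$, for any fixed $\eta>0$.
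\end{thmB}

The implications from (i), as well as the inequality $\delta_\theta\ge1$ under (ii) or (iii), follow from~\cite{Zh,DZ26}. What is new is the exclusion of the critical case $\delta_\theta=1$. In particular, a proper Ding functional is coercive. For $\theta\ge0$ this last fact is a consequence of convexity; see~\cite{DR17,BBJ}.

Our last result makes Theorem A explicit on every non-K\"ahler surface. For $n=2$, put
$$
V:=\sup_u\int_X\om_u^2<\infty,\qquad d:=\inf_{p\in C}\frac{\int_C\om_0}{\mult_pC}\in(0,+\infty],
$$
where $u$ ranges over bounded $\om_0$-psh functions and $C$ over irreducible curves. If $\om_0$ is Gauduchon, then $V=\int_X\om_0^2$.

\begin{thmC}
Let $X$ be a non-projective compact complex surface, $\om_0$ any Hermitian form, and $\theta$ a smooth twist. Then
$$
\delta_\theta(X,\om_0)\ge\min\Big\{\frac3{\sqrt V},\frac{3d}V\Big\},\qquad\text{and}\qquad
\delta_\theta(X,\om_0)\ge\frac{4d}V\quad\text{if }V\ge2d^2.
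$$
\end{thmC}

For instance, on a surface without curves, such as an Inoue surface with $b_2=0$, equation~\eqref{TE} is solvable for every smooth twist as soon as $V<9$. On a Hopf surface the second bound is attained, and the a priori estimate in Theorem A fails at $\delta_\theta=1$ (Example~\ref{ex:Hopf}). We do not claim that the condition $\delta_\theta>1$ is optimal for every Hermitian metric, and we do not know whether smooth functions $f$ suffice in Theorem B.

\subsection*{Convexity up to a constant}
Let $\mu$ be the measure attached to $\theta$, and $(U_s)_{0\le s\le1}$ a psh path with $U_0\le0$. If $\theta\ge0$, the function $L(s)=-\log\int e^{-U_s}\mu$ is convex. In general it is not, but we prove that one consequence of convexity survives:
$$
L(s)\le sL'(1)+C,
$$
with $C$ independent of the path. To see this, we write $\mu$ as an average of positively curved measures on small balls, and apply Berndtsson's theorem~\cite{Bern} to the Bergman space of each ball. The use of dual norms is borrowed from Berndtsson and Lempert~\cite{BL}. The inequality serves as a substitute for the Pohozaev identity in the blow-up analysis of mean field equations on Riemann surfaces, a subject that goes back to~\cite{BM,LS}.

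\subsection*{From solutions to potentials of basis type}
On a non-K\"ahler manifold we have neither an energy functional nor an ample line bundle. We instead cut a solution $u$ at $m$ levels by means of envelopes, in such a way that the $i$-th piece keeps a proportion at most $i/m$ of the mass. The mean of the levels replaces the energy of $u$. The mean of the pieces replaces a basis type divisor of Fujita--Odaka~\cite{FO}: it lies in a compact set, and its poles are controlled by $S$. The link between envelopes and psh paths comes from~\cite{RWN,DR16}. The use of Demailly--Koll\'ar semicontinuity to pass from valuations to uniform estimates follows~\cite{Zh,DZ26}.

\subsection*{Organization of the paper}
\begin{itemize}
\item Section 1 collects facts on bounded potentials and defines the threshold.
\item Section 2 proves the inequality for psh paths.
\item Section 3 introduces potentials of basis type and proves Theorem A.
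\item Section 4 treats the critical case on K\"ahler manifolds and proves Theorem B.
\item Section 5 deals with surfaces and proves Theorem C.
\end{itemize}

\section{Bounded potentials and the stability threshold}

We fix a compact connected Hermitian manifold $(X,\om_0)$ of dimension $n$. Our convention is $dd^c=\frac i{2\pi}\partial\bar\partial$, so our potentials are twice those of~\cite{BBJ}.

\subsection{Monge--Amp\`ere measures and envelopes}
Let $\PSH$ be the space of $\om_0$-psh functions with the $L^1$-topology. The subset $\PSH_{\sup}$ defined by $\sup_Xu=0$ is compact. For bounded $u\in\PSH$, Bedford--Taylor theory defines a positive measure $\om_u^n$; see~\cite{KN15,GL22}. Put
$$
M(u):=\int_X\om_u^n,\qquad V:=\sup_uM(u)\in(0,+\infty].
$$
The function $M$ is constant iff $dd^c\om_0=0$ and $dd^c\om_0^2=0$~\cite{GuLi,Chi}. If $n=2$, then
\begin{equation}\label{eq:M2}
M(u)=\int_X\om_0^2+2\int_Xu\,dd^c\om_0,
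\end{equation}
so $M$ extends continuously to $\PSH$, and $V<\infty$.

For $h$ bounded and usc, let $P(h)$ be the largest $\om_0$-psh function below $h$. If $u\in\PSH$ is bounded and $w=P(\min\{0,u\})$, then
\begin{equation}\label{eq:env}
\om_w^n\le\mathbf 1_{\{w=0\}}\,\om_0^n+\mathbf 1_{\{w=u<0\}}\,\om_u^n.
\end{equation}
This combines two facts from~\cite[\S\S1--2]{GL22}: the measure $\om_w^n$ is carried by $\{w=\min\{0,u\}\}$, and two bounded $\om_0$-psh functions $w\le w'$ satisfy $\om_w^n\le\om_{w'}^n$ on $\{w=w'\}$.

We shall use the following results on the Monge--Amp\`ere equation.

\begin{thm}\label{thm:MA}
Fix $p>1$ and $B>0$, and consider functions $g\ge0$ with $\|g\|_{L^p}\le B$ and $\int g^{1/n}\om_0^n\ge B^{-1}$. There is a constant $C=C(X,\om_0,p,B)$ with the following properties.
\begin{itemize}
\item[(i)] \cite{KN15,GL23} If $u\in\PSH_{\sup}$ is bounded and $\om_u^n=cg\,\om_0^n$ for some $c>0$, then $u\ge-C$.
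\item[(ii)] \cite{Ngu,LPT} There is a unique continuous $w_g\in\PSH$ with $\om_{w_g}^n=e^{w_g}g\,\om_0^n$, and $\|w_g-w_{g'}\|_\infty\le C\|g-g'\|_{L^p}^{1/n}$.
\end{itemize}
\end{thm}

\subsection{Twists and log discrepancy}
Let $\theta=\Ric(\om_0)-\om_0+dd^c\psi$ be a klt twist, and normalize $\psi$ so that $\mu:=e^{-\psi}\om_0^n$ is a probability measure. For $\f\in L^1$ we set $\Ric(e^{-\f}\om_0^n):=\Ric(\om_0)+dd^c\f$, and $\Ric(\om_u)$ means $\Ric(\om_u^n)$. Pluriharmonic functions on $X$ are constant, so~\eqref{TE} is the case $t=1$ of
\begin{equation}\label{eq:MAt}
\om_u^n=c\,e^{-tu}\mu\quad\text{for some }c>0.
\end{equation}

A \emph{prime divisor over $X$} is a connected smooth hypersurface $F$ in a smooth modification $Y\to X$. For $\f$ quasi-psh, $\ord_F(\f)$ is the generic Lelong number of its pullback along $F$, normalized by $\ord_F(\log|h|^2)=\ord_F(h)$. Set
$$
A_X(F):=1+\ord_F(K_{Y/X}),\qquad A_\theta(F):=A_X(F)-\ord_F(\psi).
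$$

\begin{thm}\label{thm:int}
Let $\f$ be a quasi-psh function on $X$.
\begin{itemize}
\item[(i)] \cite[Theorem B.5]{BBJ} We have $e^{-\f}\in L^1$ iff there is $\e>0$ with $(1+\e)\ord_F(\f)\le A_X(F)$ for all $F$.
\item[(ii)] \cite{DK,GZa} Suppose that $\f_j\to\f$ in $L^1$, with $\f_j$ quasi-psh and $dd^c\f_j\ge-C\om_0$. If $e^{-\f}$ is integrable near a compact set $K$, then $e^{-\f_j}\to e^{-\f}$ in $L^1$ near $K$.
\end{itemize}
\end{thm}

By (i), $A_\theta\ge\e_0A_X$ for some $\e_0>0$, and $e^{-\psi}\in L^q$ for some $q>1$. Skoda's uniform integrability theorem and H\"older's inequality then give $a_0\in(0,1)$ and $p_0>1$ such that
\begin{equation}\label{eq:alpha}
\sup_{w\in\PSH_{\sup}}\int_Xe^{-p_0(a_0w+\psi)}\om_0^n<\infty.
\end{equation}
Applying (i) once more, we get
\begin{equation}\label{eq:T}
T(F):=\sup_{w\in\PSH}\ord_F(w)\le a_0^{-1}A_\theta(F).
\end{equation}

\subsection{Polar mass and the expected vanishing order}\label{sec:S}
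For $w\in\PSH$ and $k>0$, put
$$
\ell_k(w):=\inf\ \liminf_{j\to\infty}\int_{\{w_j<-k\}}\om_{w_j}^n,
$$
where the infimum is over all sequences of bounded functions $w_j\in\PSH$ converging to $w$. This is nonincreasing in $k$. We call $\ell(w):=\lim_k\ell_k(w)\in[0,V]$ the \emph{polar mass} of $w$. It does not change when a constant is added to $w$.

\begin{defi}\label{def:S}
Let $F$ be a prime divisor over $X$. If $V<\infty$, set
$$
\vol(F\ge x):=V-\inf\{\ell(w)\mid w\in\PSH,\ \ord_F(w)\ge x\}
$$
for $0\le x<T(F)$, and
$$
S(F):=V^{-1}\int_0^{T(F)}\vol(F\ge x)\,dx.
$$
If $V=\infty$, set $S(F):=T(F)$. The \emph{stability threshold} is $\delta_\theta=\delta_\theta(X,\om_0):=\inf_FA_\theta(F)/S(F)$.
\end{defi}

These quantities are unchanged if $\om_0$ is replaced by another Hermitian form $\om_0+dd^c\f$. We always have $S\le T$. When $V=\infty$, the threshold is just the valuative $\alpha$-invariant.

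To compare Definition~\ref{def:S} with the usual one, let $\om_{w,\ac}$ be the absolutely continuous part of the current $\om_w$, and put $M_\ac(w):=\int_X\om_{w,\ac}^n$. We need two facts.
\begin{itemize}
\item[(a)] If $w$ is bounded, then $\om_w^n\ge\om_{w,\ac}^n$. This follows from local convolution and Fatou's lemma.
\item[(b)] If $w,w'\in\PSH$, then $\om_{w,\ac}=\om_{w',\ac}$ a.e.\ on $\{w=w'\}$. Indeed, if the Laplacian of a function is a measure, its absolutely continuous part vanishes a.e.\ on each level set~\cite[Theorem 1.1]{APR}. Apply this to $w-w'$ and to the Laplacians of finitely many constant Hermitian metrics in a chart.
\end{itemize}

\begin{lem}\label{lem:polar}
Assume that $M$ extends continuously to $\PSH$, and let $w\in\PSH$.
\begin{itemize}
\item[(i)] We have $\ell(w)\le V-M_\ac(w)$.
\item[(ii)] For each $\e>0$ there is $\f\in\PSH$ with $\f=w+O(1)$ and $\ell(w)\ge M(\f)-M_\ac(\f)-\e$.
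\end{itemize}
\end{lem}
\begin{proof}
Take $w_j=\max\{w,-j\}$ with $j>k$. By (a) and (b), the mass of $\om_{w_j}^n$ on $\{w_j\ge-k\}=\{w\ge-k\}$ is at least $\int_{\{w\ge-k\}}\om_{w,\ac}^n$. Letting $k\to\infty$ gives (i).

For (ii) we may assume $w\le-1$. Choose $k$ and bounded $w_j\to w$ with $\int_{\{w_j<-k\}}\om_{w_j}^n\le\ell(w)+\e$. Then $w_j\le0$ for large $j$, and $\f_j:=P(\min\{0,w_j+k\})$ satisfies $w_j\le\f_j\le w_j+k$. By~\eqref{eq:env},
$$
M(\f_j)\le\int_{\{\f_j=0\}}\om_0^n+\ell(w)+\e.
$$
Along a subsequence, $\f_j\to\f$ in $L^1$ and a.e., and $w\le\f\le w+k$. Fatou's lemma and (b) give
$$
\limsup_j\int_{\{\f_j=0\}}\om_0^n\le\int_{\{\f=0\}}\om_0^n\le M_\ac(\f),
$$
while $M(\f_j)\to M(\f)$.
\end{proof}

\begin{cor}\label{cor:vol}
If $M$ is constant, then $\vol(F\ge x)=\sup\{M_\ac(w)\mid\ord_F(w)\ge x\}$.
\end{cor}

Suppose that $\om_0$ is K\"ahler and $F$ lies on a K\"ahler model $\pi\colon Y\to X$. The supremum above is then Boucksom's definition~\cite{Bou} of the volume of the class $\pi^*[\om_0]-x[F]$. Hence $S$ and $\delta_\theta$ agree with the invariants of~\cite{BBJ,DZ24,DZ26}.

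\section{Psh paths and convexity up to a constant}

By a \emph{Lipschitz psh path} we mean a family $(U_s)_{0\le s\le1}$ of bounded functions in $\PSH$, Lipschitz in $s$ for the sup-norm, such that $(z,\zeta)\mapsto U_{\operatorname{Re}\zeta}(z)$ is $\om_0$-psh on $X\times\{0<\operatorname{Re}\zeta<1\}$. Such a path is convex in $s$, so it has a bounded left derivative $\dot U_1$ at $s=1$. The aim of this section is the following estimate.

\begin{thm}\label{thm:conv}
There is a constant $C_0=C_0(X,\om_0,\theta)$ with the following property. Let $t\in(0,2]$, let $U$ be a Lipschitz psh path with $U_0\le0$, and let $\nu$ be the probability measure proportional to $e^{-tU_1}\mu$. Then
$$
-\log\int_Xe^{-tU_s}\mu\le st\int_X\dot U_1\,\nu+C_0\qquad\text{for all }s\in[0,1].
$$
\end{thm}

\subsection{A positively curved partition of unity}

\begin{lem}\label{lem:part}
There are a finite measure space $(I,d\iota)$, a constant $C$, and a measurable family of continuous functions $\kappa_\iota\colon X\to[0,C]$, such that:
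\begin{itemize}
\item[(i)] $\int_I\kappa_\iota\,d\iota=1$ on $X$;
\item[(ii)] $B_\iota:=\{\kappa_\iota>0\}$ is a coordinate ball, on which $\Ric(\kappa_\iota\mu)\ge2\om_0$;
\item[(iii)] $\sup_{B_\iota}(\kappa_\iota|h|)^2\le C\int_{B_\iota}|h|^2\kappa_\iota\,\mu$ for all holomorphic functions $h$ on $B_\iota$.
\end{itemize}
\end{lem}
\begin{proof}
Choose a finite smooth partition of unity $(\chi_j)$, with each $\chi_j$ compactly supported in a chart. On $\C^n$, let $k_r(z):=c_r(1-|z|^2/r^2)_+^{2n}$, with $c_r$ chosen so that $\int k_r=1$. For small $r$, the convolution $\chi_j*k_r$, taken in the $j$-th chart, is a smooth function on $X$. Moreover $G_r:=\sum_j\chi_j*k_r$ tends to $1$ in $C^2$ as $r\to0$.

Let $I$ be the disjoint union of the supports of the $\chi_j$, with the measure $\chi_j(a)\,da$ on the $j$-th piece. For $\iota=(j,a)$, put
$$
\kappa_\iota(z):=k_r(z-a)/G_r(z).
$$
Then (i) holds. On $B_\iota$ we have $-dd^c\log\kappa_\iota\ge2nr^{-2}dd^c|z|^2+dd^c\log G_r$. Since $\psi$ is quasi-psh, $\Ric(\mu)$ is bounded below by a multiple of $\om_0$. Thus (ii) holds for small $r$, which we now fix.

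Let $z\in B_\iota$ be at distance $\rho$ from the boundary. On $B(z,\rho/2)$ the function $\kappa_\iota$ is comparable to $\rho^{2n}$, uniformly in $z$ and $\iota$. As $\psi$ is bounded above, $\mu$ dominates a multiple of Lebesgue measure. The mean value inequality on $B(z,\rho/2)$ therefore gives $|h(z)|^2\le C\rho^{-4n}\int|h|^2\kappa_\iota\,\mu$, which proves (iii).
\end{proof}

\subsection{Dual norms}
Fix $t$ and $U$ as in Theorem~\ref{thm:conv}, and fix $\iota\in I$. The norms
$$
\|h\|_s^2:=\int_{B_\iota}|h|^2e^{-tU_s}\kappa_\iota\,\mu,\qquad0\le s\le1,
$$
are mutually equivalent. They thus define a single Hilbert space $H$ of holomorphic functions on $B_\iota$, which contains the constants. The next lemma is a form of Berndtsson's theorem~\cite{Bern,BL}. Since our weights are singular, we recall how it follows from sharp $L^2$-extension, as in~\cite{GZb,HPS}.

\begin{lem}\label{lem:dual}
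For each nonzero $\xi\in H^*$, the function $N(s):=\log\|\xi\|_s^2$ is continuous and convex on $[0,1]$.
\end{lem}
\begin{proof}
The function $N$ is Lipschitz because $U$ is. By Lemma~\ref{lem:part}~(ii), the density of $e^{-tU_{\operatorname{Re}\zeta}}\kappa_\iota\mu$ with respect to Lebesgue measure is $e^{-\phi(z,\zeta)}$, with $\phi$ psh in $(z,\zeta)$.

Let $D$ be a disc in the strip centered at $s\in(0,1)$. Choose $h\in H$ with $\|h\|_s=1$ and $|\xi(h)|=\|\xi\|_s$. By the Ohsawa--Takegoshi theorem with optimal constant~\cite{Blo,GZb}, $h$ extends to a holomorphic function $h_\zeta(z)$ on $B_\iota\times D$ such that the mean of $\|h_\zeta\|^2_{\operatorname{Re}\zeta}$ over $D$ is at most $1$. The norms being uniformly equivalent, $\zeta\mapsto h_\zeta$ is a holomorphic map to $H$. Hence $\log|\xi(h_\zeta)|^2$ is subharmonic, and
$$
N(s)\le\frac1{|D|}\int_D\Big(N(\operatorname{Re}\zeta)+\log\|h_\zeta\|^2_{\operatorname{Re}\zeta}\Big)\le\frac1{|D|}\int_DN(\operatorname{Re}\zeta),
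$$
by Jensen's inequality. So $N(\operatorname{Re}\zeta)$ is subharmonic, which means that $N$ is convex.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conv}}
Put $p_\iota:=\int\kappa_\iota\,\nu>0$ and $L_\iota(s):=-\log\|1\|_s^2$. We apply Lemma~\ref{lem:dual} to
$$
\xi(h):=p_\iota^{-1}\int h\,\kappa_\iota\,\nu=\frac{\langle h,1\rangle_1}{\|1\|_1^2}.
$$
Since $\xi(1)=1$, we have $N\ge L_\iota$ on $[0,1]$, and equality holds at $s=1$. The left derivatives at $1$ therefore satisfy
$$
N'(1)\le L_\iota'(1)=\frac t{p_\iota}\int\dot U_1\,\kappa_\iota\,\nu.
$$
Since $U_0\le0$ and $\nu$ has mass one, Lemma~\ref{lem:part}~(iii) gives $N(0)\le\log C-2\log p_\iota$. Convexity gives $N(s)\le N(0)+sN'(1)$. Using $\kappa_\iota\le C$, we obtain
$$
-\log\int_Xe^{-tU_s}\mu\le L_\iota(s)+\log C\le2\log C-2\log p_\iota+\frac{st}{p_\iota}\int\dot U_1\,\kappa_\iota\,\nu.
$$
Now integrate against $p_\iota\,d\iota$, which is a probability measure by Lemma~\ref{lem:part}~(i). The last term yields $st\int\dot U_1\,\nu$. Since $-p\log p\le1$ for all $p>0$, the theorem holds with $C_0=2\log C+2\int_Id\iota$. \qed

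\section{Stability and twisted Einstein currents}

Throughout this section we assume $\delta_\theta>1$. Theorem A will follow from an a priori estimate.

\begin{thm}\label{thm:apriori}
There is a constant $C$ such that every bounded solution $u\in\PSH_{\sup}$ of~\eqref{eq:MAt}, with $t\in[-1,1]$, satisfies $u\ge-C$.
\end{thm}

\subsection{Potentials of basis type}
For $q\in(0,1]$, let $\cK_q$ be the closure of the set of bounded $w\in\PSH_{\sup}$ with $\int_{\{w<0\}}\om_w^n\le qV$. The set $\cK_q$ is compact, and $\ell\le qV$ on it.

\begin{defi}
A \emph{potential of $m$-basis type} is a function $v=\frac1m\sum_{i=1}^mw_i$ with $w_i\in\cK_{i/m}$.
\end{defi}

These potentials are nonpositive, and form a compact set $\cB_m\subset\PSH$.

\begin{lem}\label{lem:basis}
There are $m\ge1$, $b>1$ and $p>1$ such that $\sup_{v\in\cB_m}\int_Xe^{-p(bv+\psi)}\om_0^n<\infty$.
\end{lem}
\begin{proof}
We first claim that, for all $v\in\cB_m$ and all $F$,
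\begin{equation}\label{eq:ordv}
\ord_F(v)\le S(F)+T(F)/m.
\end{equation}
This is trivial if $V=\infty$. Otherwise, let $0\le x<T(F)$. If $\ord_F(w_i)\ge x$, then $V-\vol(F\ge x)\le\ell(w_i)\le Vi/m$. At most $m\vol(F\ge x)/V+1$ indices $i\le m$ have this property. Since
$$
\ord_F(v)=\frac1m\int_0^{T(F)}\#\{i\mid\ord_F(w_i)\ge x\}\,dx,
$$
the claim follows.

Fix $b\in(1,\delta_\theta)$. By~\eqref{eq:T} and~\eqref{eq:ordv}, there are $m$ and $\eta\in(0,1)$ such that $b\ord_F(v)\le(1-\eta)A_\theta(F)$ for all $v\in\cB_m$ and all $F$. Hence
$$
\ord_F(bv+\psi)\le A_X(F)-\eta A_\theta(F)\le(1-\eta\e_0)A_X(F).
$$
Choose $p>1$ with $p(1-\eta\e_0)<1$. By Theorem~\ref{thm:int}, the integral in the statement is a finite continuous function of $v$ on the compact set $\cB_m$.
\end{proof}

\subsection{Cutting a potential}

\begin{lem}\label{lem:cut}
Let $u\in\PSH_{\sup}$ be bounded with $M(u)>0$, put $\nu:=\om_u^n/M(u)$, and let $m\ge1$. There are $v\in\cB_m$, a number $\bar\tau\le0$ and a Lipschitz psh path $U$ such that
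$$
u\ge v+\bar\tau,\qquad U_0\le0,\qquad U_1=u,\qquad\int_X\dot U_1\,\nu\le\bar\tau.
$$
\end{lem}
\begin{proof}
For $\tau\le0$, set
$$
w_\tau:=P(\min\{0,u-\tau\}),\qquad\Gamma_\tau:=\{w_\tau+\tau=u\}.
$$
We have $u\le w_\tau\le0$, so $w_\tau$ is bounded and lies in $\PSH_{\sup}$. The function $w_\tau+\tau=P(\min\{\tau,u\})\le u$ is nondecreasing and $1$-Lipschitz in $\tau$. Hence the sets $\Gamma_\tau$ increase, and $\Gamma_\tau=\bigcap_{\tau'>\tau}\Gamma_{\tau'}$ for $\tau<0$. Also $\Gamma_\tau=\emptyset$ for $\tau<\inf u$, and $\Gamma_0=X$. We may therefore define
$$
\tau_i:=\min\{\tau\le0\mid\nu(\Gamma_\tau)\ge i/m\},\qquad1\le i\le m.
$$
For $\tau<\tau_i$, inequality~\eqref{eq:env} gives
$$
\int_{\{w_\tau<0\}}\om_{w_\tau}^n\le M(u)\,\nu(\Gamma_\tau)\le Vi/m.
$$
Letting $\tau\nearrow\tau_i$, we get $w_{\tau_i}\in\cK_{i/m}$. Put
$$
v:=\frac1m\sum_iw_{\tau_i},\qquad\bar\tau:=\frac1m\sum_i\tau_i,\qquad U_s:=\max\{u,\,w_{\tau_1}+s\tau_1,\dots,w_{\tau_m}+s\tau_m\}.
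$$
Then $v\in\cB_m$, and $U$ is a Lipschitz psh path with $U_0\le0$. Since $w_\tau+\tau\le u$, we have $v+\bar\tau\le u$ and $U_1=u$.

On $\Gamma_{\tau_i}$ we have $U_s\ge u-(1-s)\tau_i$, and hence $\dot U_1\le\tau_i$. As $\nu(\Gamma_{\tau_m})=1$, summation by parts gives
$$
\int\dot U_1\,\nu\le\tau_m-\sum_{i<m}(\tau_{i+1}-\tau_i)\,\nu(\Gamma_{\tau_i})\le\tau_m-\sum_{i<m}(\tau_{i+1}-\tau_i)\frac im=\bar\tau,
$$
as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:apriori}}
Below, $C$ denotes constants independent of $u$ and $t$. Put $g:=e^{-tu-\psi}$. By Jensen's inequality and the compactness of $\PSH_{\sup}$, we have $\int g^{1/n}\om_0^n\ge C^{-1}$. In view of Theorem~\ref{thm:MA}~(i), it suffices to bound $g$ in $L^p$ for a fixed $p>1$. For $t\le a_0$, this follows from~\eqref{eq:alpha}.

Let $t\in[a_0,1]$. Take $m,b,p$ from Lemma~\ref{lem:basis}, and then $v,\bar\tau,U$ from Lemma~\ref{lem:cut}. Equation~\eqref{eq:MAt} says that the measures called $\nu$ in Lemma~\ref{lem:cut} and in Theorem~\ref{thm:conv} coincide. Consider the convex function
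$$
\Lambda(r):=\log\int_Xe^{-r(u-\bar\tau)}\mu.
$$
We have three estimates:
$$
\Lambda(t)\ge-C_0,\qquad\Lambda(a_0)\le a_0\bar\tau+C,\qquad\Lambda(b)\le\log\int_Xe^{-bv}\mu\le C.
$$
They come respectively from Theorem~\ref{thm:conv} with $s=1$, from~\eqref{eq:alpha}, and from Lemma~\ref{lem:basis}. Since $t\le1<b$ and $\bar\tau\le0$, convexity gives
$$
-C_0\le\frac{b-1}{b-a_0}\,a_0\bar\tau+C.
$$
Thus $\bar\tau\ge-C$, and $u\ge v-C$. It follows that $g\le Ce^{-bv-\psi}$, which is bounded in $L^p$ by Lemma~\ref{lem:basis}. \qed

\subsection{Proof of Theorem A}
The uniform bound is the case $t=1$ of Theorem~\ref{thm:apriori}. To prove existence, choose $R>1$ such that all solutions in that theorem satisfy $\|u\|_\infty\le R-1$. The set
$$
K:=\{u\in\PSH\mid-R\le u\le0\}\times[-1,1]
$$
is compact and convex in $L^1\times\R$. For $(u,t)\in K$, let $w$ be the continuous solution of
$$
\om_w^n=e^{w-(1+t)u}\mu,
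$$
and put $\Phi(u,t):=w-\sup_Xw$. By dominated convergence, $e^{-(1+t)u-\psi}\in L^{p_0}$ depends continuously on $(u,t)$. So $\Phi\colon K\to C^0(X)$ is continuous, by Theorem~\ref{thm:MA}~(ii). If $\Phi(u,t)=u$, then $u$ solves~\eqref{eq:MAt}. Moreover, $\Phi(u,-1)$ solves~\eqref{eq:MAt} with $t=-1$ for every $u$, so its sup-norm is at most $R-1$.

Pick a continuous function $\chi\colon\R\to[-1,1]$ equal to $1$ on $(-\infty,R-1]$ and to $-1$ on $[R,\infty)$. By Schauder's theorem, the map
$$
(u,t)\mapsto\big(\max\{\Phi(u,t),-R\},\ \chi(\|\Phi(u,t)\|_\infty)\big)
$$
has a fixed point $(u,t)\in K$. If $\|\Phi(u,t)\|_\infty\ge R$, then $t=-1$, which contradicts the previous paragraph. Hence $u=\Phi(u,t)$ is a continuous solution of~\eqref{eq:MAt}. It then satisfies $\|u\|_\infty\le R-1$, so $t=1$.

Finally, by~\cite{KN19}, a continuous $\om_0$-psh solution of $\om_u^n=e^{G(u,z)}\om_0^n$ with $G$ smooth is itself smooth. This applies when $\theta$ is smooth. \qed

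\section{Minimizers and properness in the K\"ahler case}

In this section $\om_0$ is K\"ahler, and $\theta$ is an arbitrary klt twist.

\subsection{The Ding functionals}
Let $\cE^1$ be the space of finite energy potentials. Put $\MA(u):=V^{-1}\om_u^n$, and let $\opE$ be the primitive of $\MA$ with $\opE(0)=0$. We use $\opJ(u):=\sup_Xu-\opE(u)$, which differs from the Aubin energy by a bounded amount. For $t>0$, set
$$
\opD_t(u):=-\log\int_Xe^{-t(u-\opE(u))}\mu.
$$
This is concave in $t$ and invariant under adding constants to $u$. The Ding functional of $\theta$ is $\opD_1$. We use the following standard facts~\cite{BBGZ,BBEGZ,BBJ}.
\begin{itemize}
\item[(E1)] The set $\cE^1_R:=\{u\in\PSH_{\sup}\mid\opJ(u)\le R\}$ is compact, and $\opE$ is usc. For each $q<\infty$, the map $u\mapsto e^{-u}$ is continuous from $\cE^1_R$ to $L^q(\mu)$. Solutions of~\eqref{eq:MAt} in $\cE^1$ are bounded.
\item[(E2)] For $u\in\cE^1$ and $h\in C^0(X)$, we have $\opE(P(u+sh))=\opE(u)+s\int h\MA(u)+o(s)$ as $s\to0$. Minimizers of $\opD_t$ solve~\eqref{eq:MAt}.
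\item[(E3)] We have $\opE(w)-\opE(u)\le\int(w-u)\MA(u)$ on $\cE^1$. If $u$ is bounded, the psh geodesic from $0$ to $u$ is a Lipschitz psh path with $\opE(U_s)=s\opE(u)$.
\end{itemize}
We also use the theorem of Zhang~\cite{Zh} and Darvas--Zhang~\cite[Theorem 1.3]{DZ26}:
\begin{equation}\label{eq:DZ}
\delta_\theta=\sup\{t>0\mid\inf\nolimits_{\cE^1}\opD_t>-\infty\}.
\end{equation}
By~\eqref{eq:alpha}, $\opD_t\ge t\opJ-C$ for $t\le a_0$. Concavity in $t$ then shows that $\opD_t$ is \emph{coercive} for all $t<\delta_\theta$, meaning that $\opD_t\ge\e\opJ-C$ for some $\e,C>0$.

\subsection{Properness implies coercivity}
The first step produces solutions by a minimax in the parameter $t$. It is a variant of the microcanonical variational principle, for which see~\cite{Berm}.

\begin{lem}\label{lem:minimax}
Let $0<a<b$. Assume that $\opD_a$ is coercive, and that all solutions of~\eqref{eq:MAt} with $t\in[a,b]$ satisfy $\opJ\le R$. Then $\opD_b$ is bounded below.
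\end{lem}
\begin{proof}
For $k>0$, put $\Psi_k(u):=\max_{t\in[a,b]}(\opD_t(u)+kt)$. This functional is coercive, and lsc on each set $\cE^1_{R'}$. It thus has a minimizer $u=u_k$, with $\sup u=0$. The function $t\mapsto\opD_t(u)+kt$ is strictly concave unless $u=0$, in which case it equals $kt$. In both cases it has a unique maximum point $t_0\in[a,b]$.

We claim that $u$ solves~\eqref{eq:MAt} with $t=t_0$. Given $h\in C^0(X)$, set
$$
G(s,t):=-\log\int e^{-t(u+sh)}\mu-t\opE(P(u+sh))+kt,
$$
and let $t_s$ maximize $G(s,\cdot)$ on $[a,b]$. Since $G(s,\cdot)\to G(0,\cdot)$ uniformly, $t_s\to t_0$ as $s\to0$. Since $P(u+sh)\le u+sh$,
$$
G(s,t_s)\ge\Psi_k(P(u+sh))\ge\Psi_k(u)\ge G(0,t_s).
$$
Let $\nu_t$ be the probability measure proportional to $e^{-tu}\mu$. By (E2),
$$
G(s,t)-G(0,t)=st\int h\,(\nu_t-\MA(u))+o(s),
$$
uniformly in $t\in[a,b]$. Take $t=t_s$ and let $s\to0$ from either side. This gives $\int h\,(\nu_{t_0}-\MA(u))=0$, and the claim follows.

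Consequently $u_k\in\cE^1_R$, so $\opD_b(u_k)\ge-C$ with $C$ independent of $k$. Given $w\in\cE^1$, the function $t\mapsto\opD_t(w)$ is Lipschitz on $[a,b]$. For large $k$ we therefore have
$$
\opD_b(w)+kb=\Psi_k(w)\ge\Psi_k(u_k)\ge-C+kb,
$$
and hence $\opD_b(w)\ge-C$.
\end{proof}

\begin{prop}\label{prop:proper}
If $\opD_1$ is proper, then $\delta_\theta>1$.
\end{prop}
\begin{proof}
By (E1), $\opD_1$ is bounded below, so $\delta_\theta\ge1$. Let $C_0$ be as in Theorem~\ref{thm:conv}, and choose $R>0$ with $\opD_1\ge C_0+1$ on $\{\opJ=R\}$. By (E1), $\opD_t\to\opD_1$ uniformly on $\cE^1_R$ as $t\to1$. So there is $\e\in(0,1)$ such that $\opD_t>C_0$ on $\{\opJ=R\}$ whenever $|t-1|\le\e$.

Let $u$ solve~\eqref{eq:MAt} for such a $t$, and let $U$ be the geodesic from $0$ to $u$. Applying (E3) with $w=U_s$ and letting $s\to1$, we get $\int\dot U_1\MA(u)\le\opE(u)$. Theorem~\ref{thm:conv} now gives $\opD_t(U_s)\le C_0$ for all $s\in[0,1]$. The continuous function $s\mapsto\opJ(U_s)$ vanishes at $0$ and never takes the value $R$. Hence $\opJ(u)<R$.

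Lemma~\ref{lem:minimax} applies with $a=1-\e$ and $b=1+\e$, and~\eqref{eq:DZ} yields $\delta_\theta\ge1+\e$.
\end{proof}

\subsection{Twists without minimizers}
For $u\in\cE^1$, put $\sigma_u:=e^{-(u-\opE(u))}\mu$. Up to an additive constant, the Ding functional of $\theta+dd^cf$ is $u\mapsto-\log\int e^{-f}\sigma_u$.

\begin{prop}\label{prop:nomin}
If $\opD_1$ is not proper and $\eta>0$, there is a continuous $\eta\om_0$-psh function $f$ such that $u\mapsto\int e^{-f}\sigma_u$ has no maximum on $\cE^1$.
\end{prop}
\begin{proof}
If $\opD_1$ is unbounded below, take $f=0$. Otherwise
$$
Q(R):=\sup\{\sigma_u(X)\mid\opJ(u)\ge R\}
$$
is finite, and decreases to a limit $Q$ as $R\to\infty$. We have $Q>0$, since $\opD_1$ is not proper.

Choose $u_j\in\cE^1\cap\PSH_{\sup}$ with $\opJ(u_j)\to\infty$, $\sigma_{u_j}(X)\to Q$, and $u_j\to u_\infty$ in $\PSH$. Let $Z$ be the set of points near which $e^{-u_\infty-\psi}$ is not integrable. It is the zero locus of a multiplier ideal, hence a proper analytic subset. As $\sigma_{u_j}=e^{-\opJ(u_j)}e^{-u_j}\mu$, Theorem~\ref{thm:int}~(ii) shows that $\sigma_{u_j}(K)\to0$ for each compact $K\subset X\setminus Z$. Therefore $\int e^{-f}\sigma_{u_j}\to Q$ for every continuous $f$ that vanishes on $Z$. It remains to find such an $f$, which is $\eta\om_0$-psh and satisfies
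\begin{equation}\label{eq:less}
\int e^{-f}\sigma_u<Q\quad\text{for all }u\in\cE^1.
\end{equation}

Pick an $\om_0$-psh function $g\le0$ with $e^g$ continuous and $\{g=-\infty\}=Z$; see~\cite[Lemma 2.1]{DP}. For $\e>0$, the function $e^{\e g}$ is continuous and $\e\om_0$-psh. It vanishes on $Z$, and tends to $1$ off $Z$ as $\e\to0$.

Choose $0=R_0<R_1<\cdots$ tending to infinity so fast that the numbers
$$
c_k:=\log(Q(R_k)/Q)+2^{-k}
$$
have a finite sum $c$. For $u$ with $R_k\le\opJ(u)\le R_{k+1}$, the densities $\sigma_u/\mu$ are bounded in $L^2(\mu)$, by (E1). Uniformly for such $u$, we thus have
$$
\lim_{\e\to0}\int\exp(-c_ke^{\e g})\,\sigma_u=e^{-c_k}\sigma_u(X)\le e^{-2^{-k}}Q.
$$
Fix $\e_k\in(0,\eta/c)$ for which the integral is less than $Q$ for all these $u$. The series $f:=\sum_kc_ke^{\e_kg}$ converges uniformly. Its sum is $\eta\om_0$-psh and vanishes on $Z$. Since $f\ge c_ke^{\e_kg}$ for each $k$, it satisfies~\eqref{eq:less}.
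\end{proof}

\subsection{Proof of Theorem B}
Assume (i). Then $\opD_1$ is coercive. So is the Ding functional of $\theta+dd^cf$, which differs from $\opD_1$ by a bounded amount. By (E1) and (E2) it has a minimizer, which solves the twisted equation. This is (ii). Proposition~\ref{prop:nomin} gives (ii)$\Rightarrow$(iii), even if (ii) is only assumed for $\eta\om_0$-psh functions. Proposition~\ref{prop:proper} gives (iii)$\Rightarrow$(i). \qed

\begin{exam}\label{ex:torus}
The minimizing property cannot be dropped from (ii). Let $X$ be a flat elliptic curve of area $V\in(2,4)$, and let $\theta$ be smooth, so that $\delta_\theta=2/V<1$. For the twist $\theta+dd^cf$, equation~\eqref{TE} is the mean field equation with parameter $4\pi V\in(8\pi,16\pi)$ and weight $e^{-\psi-f}$. It is solvable for every smooth $f$ by~\cite{DJLW}, and then for every continuous $f$ by approximation and the compactness theorem of~\cite{BM,LS}.
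\end{exam}

\section{The stability threshold of a non-projective surface}

We now assume that $X$ is a non-projective surface, $\om_0$ is any Hermitian form, and $\theta$ is smooth, so that $A_\theta=A_X$. Let $\Sigma:=\{y\in\R_{\ge0}^2\mid y_2\le d\}$. Theorem C rests on the following lower bound for the polar mass.

\begin{prop}\label{prop:area}
For each prime divisor $F$ over $X$ there are $a,b\ge0$ with $a+b=A_X(F)$ such that, for all $w\in\PSH$,
$$
\ell(w)\ge2\area\{y\in\Sigma\mid ay_1+by_2\le\ord_F(w)\}.
$$
\end{prop}

\subsection{Loss of mass along curves}
For a smooth real $(1,1)$-form $\gamma$ and a quasi-psh function $w$ on a compact complex surface $Y$, put $M_\gamma(w):=\int\gamma^2+2\int w\,dd^c\gamma$.

\begin{lem}\label{lem:Siu}
Assume $\gamma+dd^cw\ge0$, and let $D=\sum_C\ord_C(w)[C]$ be the divisorial part of its Siu decomposition. Then
$$
\int_Y(\gamma+dd^cw)_\ac^2\le M_\gamma(w)-2\int_Y\gamma\wedge D+D^2,
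$$
where $D^2$ is the self-intersection of the cohomology class of $D$.
\end{lem}
\begin{proof}
Write $D=\beta+dd^cg$, with $\beta$ smooth and closed. The current $(\gamma-\beta)+dd^c(w-g)$ is positive, has no divisorial part, and has the same absolutely continuous part as $\gamma+dd^cw$. By Stokes' theorem, $M_{\gamma-\beta}(w-g)$ is the right-hand side of the inequality. We may therefore assume $D=0$.

Fix a Hermitian form $\om_Y$. Demailly's regularization theorem, in the form of~\cite[Theorem 2.4]{Bou}, gives functions $w_k\to w$ with analytic singularities and Lelong numbers at most those of $w$. They satisfy $(dd^cw_k)_\ac\to(dd^cw)_\ac$ a.e., and $\gamma_k+dd^cw_k\ge0$, where $\gamma_k=\gamma+\e_k\om_Y$ and $\e_k\to0$.

Each $w_k$ has finitely many poles. Near each of them, replace $w_k$ by $\max\{w_k,C|z|^2-j\}$, with $C$ fixed and large, and $j\gg1$. We get bounded $\gamma_k$-psh functions $w_{k,j}$ that decrease to $w_k$, and agree with it off shrinking neighborhoods of the poles. The measure $(\gamma_k+dd^cw_{k,j})^2$ has mass $M_{\gamma_k}(w_{k,j})$, and dominates the square of the absolutely continuous part. Letting $j\to\infty$, we get $\int(\gamma_k+dd^cw_k)_\ac^2\le M_{\gamma_k}(w_k)$. Fatou's lemma finishes the proof.
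\end{proof}

\subsection{Infinitely near points}
Suppose that the center of $F$ is a point $p$. Blowing up the successive centers of $F$, we reach after $k$ steps a model $\pi\colon Y\to X$ on which $F$ is the last exceptional curve. Let $E_1,\dots,E_k$ be the total transforms of the exceptional curves, so that $E_i\cdot E_j=-\delta_{ij}$. Put $m_i:=\ord_F(E_i)$ and $A:=A_X(F)=1+\sum m_i$. The next inequalities are well known; compare~\cite{FJ}.

\begin{lem}\label{lem:mult}
For each germ of curve $C$ through $p$, we have $m_1\le\ord_F(C)\le(A-m_1)\mult_pC$. Moreover $\sum_im_i^2\le m_1(A-m_1)$.
\end{lem}
\begin{proof}
The lower bound holds because $m_1$ is the order along $F$ of the maximal ideal of $p$. Let $C'$ be a general smooth germ through $p$, so that $(C\cdot C')_p=\mult_pC$. By inversion of adjunction~\cite[Theorem 5.50]{KM}, the divisor $C'+(\mult_pC)^{-1}C$ is log canonical at $p$. Since $\ord_F(C')\ge m_1$, this gives the upper bound.

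We prove the last inequality by induction on $k$, the case $k=1$ being clear. Over the blowup of $p$, the log discrepancy of $F$ is $A'=A-m_1$. The first assertion, applied to the exceptional curve of this blowup, gives $m_2\le m_1\le A'-m_2$. Hence
$$
\sum_{i\ge2}m_i^2\le m_2(A'-m_2)\le m_1(A'-m_1),
$$
and it remains to add $m_1^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:area}]
By~\eqref{eq:M2} and Lemma~\ref{lem:polar}~(ii), it suffices to prove the bound with $M(w)-M_\ac(w)$ in place of $\ell(w)$. Let $D=\sum_j\lambda_j[C_j]$ be the divisorial part of $\om_w$. A surface that carries a divisor of positive self-intersection is projective~\cite[Theorem IV.6.2]{BHPV}. By approximation, we thus have $D^2\le0$.

If $F$ is a curve on $X$, take $(a,b)=(1,0)$. Lemma~\ref{lem:Siu} gives $M(w)-M_\ac(w)\ge2d\ord_F(w)$, which is the desired bound.

Otherwise we use the notation above, and take $a=A-m_1$ and $b=m_1$. Put $\lambda:=\sum_j\lambda_j\mult_pC_j$. Then $\int\om_0\wedge D\ge d\lambda$, where $d\lambda$ is read as $0$ if $X$ has no curves. The divisorial part of $\pi^*\om_w$ is $\pi^*D+\sum_ir_iE_i$, for some real numbers $r_i$. Applying Lemma~\ref{lem:Siu} on $Y$ with $\gamma=\pi^*\om_0$, we get
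$$
M(w)-M_\ac(w)\ge2d\lambda+r^2,\qquad r:=\Big(\sum_ir_i^2\Big)^{1/2}.
$$
On the other hand, Lemma~\ref{lem:mult} and the Cauchy--Schwarz inequality give
$$
\ord_F(w)=\ord_F(D)+\sum_ir_im_i\le a\lambda+r\sqrt{ab}.
$$
The region in the statement is therefore covered by two sets. One is the rectangle $\{y\in\Sigma\mid y_1\le\lambda\}$, of area $d\lambda$. The other is the triangle
$$
\{y_1\ge\lambda,\ y_2\ge0,\ a(y_1-\lambda)+by_2\le r\sqrt{ab}\},
$$
of area $r^2/2$.
\end{proof}

\subsection{Proof of Theorem C}
Let $\Delta\subset\Sigma$ be a polygon of area $V/2$, with barycenter $(\bar y_1,\bar y_2)$. Given $F$, take $a,b$ from Proposition~\ref{prop:area}. For $0\le x<T(F)$ we have
$$
\vol(F\ge x)\le2\area\{y\in\Delta\mid ay_1+by_2>x\}.
$$
Integration in $x$ gives $S(F)\le a\bar y_1+b\bar y_2$. Hence $\delta_\theta\ge1/\max\{\bar y_1,\bar y_2\}$.

For the first bound, put $h:=\min\{\sqrt V,d\}$, and let $\Delta$ be the triangle with vertices $(0,0)$, $(V/h,0)$ and $(0,h)$. Then $\bar y_2\le\bar y_1=V/(3h)$. For the second, let $\Delta=[0,V/(2d)]\times[0,d]$. If $V\ge2d^2$, then $\bar y_2\le\bar y_1=V/(4d)$. \qed

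\begin{exam}\label{ex:Hopf}
Let $X=(\C^2\setminus\{0\})/(z\sim2z)$, with its elliptic fibration $\pi\colon X\to\P^1$. The only curves on $X$ are the fibers. Put $\rho:=\log|z|^2$, so that $dd^c\rho=\pi^*\om_\FS$, and consider the Gauduchon metric
$$
\om_0:=2\pi^*\om_\FS+c\,i\partial\rho\wedge\bar\partial\rho.
$$
Choose $c>0$ so that the fibers have area $d\le2$. Then $V=4d\ge2d^2$, so Theorem C gives $\delta_\theta\ge1$ for smooth $\theta$.

Take $\theta=\Ric(\om_0)-\om_0$. For potentials pulled back from $\P^1$, equation~\eqref{TE} reduces to the K\"ahler--Einstein equation on $\P^1$. It thus has the solutions
$$
u_r=2\log\frac{|z_1|^2+r|z_2|^2}{|z_1|^2+|z_2|^2},\qquad r>0,
$$
whose oscillations are unbounded. By Theorem A, $\delta_\theta\le1$. So $\delta_\theta=4d/V=1$, and the a priori estimate in Theorem A does not extend to the critical value.
\end{exam}

\end{document}
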